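\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{examples}{Examples}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}_2^+(\mathbb R)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Totally geodesic subsets of Teichm\"uller space]{Totally geodesic
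subsets of Teichm\"uller space are complex submanifolds or their real forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every totally geodesic subset of Teichm\"uller space is a
complex submanifold, or a real form of a totally geodesic complex
submanifold. Apart from points, geodesics and Teichm\"uller disks, there are
finitely many such sets up to the mapping class group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the real totally geodesic subsets of the Teichm\"uller
space $\T_{g,n}$ in its Teichm\"uller metric. A nonempty subset is
\emph{convex} if it contains the geodesic segment between any two of its
points, and \emph{totally geodesic} if it contains the complete real geodesic
through them. No regularity is assumed. A \emph{real form} of a complex
manifold is the nonempty fixed locus of an antiholomorphic involution. Our
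main theorem is the following.

\begin{thm}\label{thm:main}
A totally geodesic subset of $\T_{g,n}$ is either a closed complex
submanifold, or a real form of a totally geodesic complex submanifold.
Moreover, every convex subset of $\T_{g,n}$ is contained in a totally geodesic
subset in which it has nonempty interior.
\end{thm}

The proof loosely resembles that of Antonakoudis~\cite{Ant1}. It plays the linear
description of geodesics, by pairs of measured foliations, against the
non-algebraic behavior of the Teichm\"uller metric.

Counting dimensions gives a first consequence.

\begin{cor}
A totally geodesic submanifold of $\T_{g,n}$ of real dimension greater than
$3g-3+n$ is complex. In particular, when $\dim_\C\T_{g,n}\ge2$ there are no
totally geodesic real hypersurfaces.
\end{cor}

Much is known about the complex case. Besides Teichm\"uller disks and covering
constructions, there are the primitive surfaces found in~\cite{MMW}
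and~\cite{EMMW}. Wright~\cite{Wri} proved that totally geodesic complex
submanifolds of dimension at least two project to algebraic subvarieties of
the moduli space $\M_{g,n}$, and that each $\M_{g,n}$ contains finitely many
of these. His argument uses the action of $\GL$ on the quadratic differentials
tangent to the submanifold. For a real submanifold only the diagonal subgroup
acts, and its orbit closures obey no comparable rigidity. Nevertheless, we can
remove the hypothesis that the submanifold is complex.

\begin{thm}\label{thm:finite}
The totally geodesic subsets of $\T_{g,n}$ other than points, geodesics and
Teichm\"uller disks fall into finitely many orbits of the mapping class group.
They form a locally finite family, so each has closed image in $\M_{g,n}$.
\end{thm}

As an application, we find the dimension of the convex hull of three points in
general position, however close together they are.

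\begin{thm}\label{thm:hull}
There is a closed, nowhere dense subset $Z\subset\T_{g,n}$ with the following
property. If three points do not lie on one Teichm\"uller disk and are not all
in $Z$, then their convex hull has nonempty interior in $\T_{g,n}$.
\end{thm}

\begin{proof}
Let $Z$ be the union of the sets in Theorem~\ref{thm:finite} other than
$\T_{g,n}$ itself. It is a locally finite union of closed submanifolds of
positive codimension. By Theorem~\ref{thm:main} the hull has interior in a
totally geodesic set containing it, and the hypotheses leave $\T_{g,n}$ as the
only possibility.
\end{proof}

\subsection*{Questions}
Theorem~\ref{thm:main} reduces the real classification problem to the complex
one; it does not list the complex examples. Two further questions remain.

\smallskip
\noindent\textbf{1.} What are the real forms of the primitive surfaces
of~\cite{MMW} and~\cite{EMMW}?

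\noindent\textbf{2.} Does Theorem~\ref{thm:main} hold for finite-dimensional
totally geodesic submanifolds of infinite-dimensional Teichm\"uller spaces,
provided they are joined by unique geodesics?

\subsection*{Notes and References}
Antonakoudis~\cite{Ant1} excludes holomorphic isometries between Teichm\"uller
spaces and bounded symmetric domains by two arguments. The first attaches a
pair of foliations to each geodesic of a totally geodesic subspace, and tests
their intersection pairing by rotating the quadratic differential. The second
compares an algebraic function with the Teichm\"uller distance, which has
logarithmic singularities by a theorem of Rees~\cite{Rees}. The intersection
pairing also appears, in infinitesimal form, in \S\ref{sec:convex}. Loose
analogues of the second argument appear
along a Teichm\"uller disk in \S\ref{sec:convex}, and within one cotangent
space in \S\ref{sec:real}, where the logarithms are recorded by monodromy. The
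transcendence we need is supplied by Eskin, Filip and Wright~\cite{EFW}, whose
work also underlies~\cite{Wri}.

The closest earlier result on real submanifolds known to us
is~\cite{Ant2}: a totally geodesic hyperbolic plane of curvature $-4$ is a
Teichm\"uller disk. Two real forms of dimension two are studied in~\cite{Toy}.
For more on the complex case see \cite{AW}, \cite{BS} and~\cite{Jia}. For
convexity see~\cite{FR}, where Masur's question whether three points can have
all of $\T_{g,n}$ as their hull is discussed; Theorem~\ref{thm:hull} concerns
only the dimension of the hull.

The use of singularities of the norm to obtain rigidity goes back to
Royden~\cite{Roy}. Our reduction from convex sets to submanifolds adapts an
argument of Cheeger and Gromoll~\cite{CG}.

\section{Preliminaries}\label{sec:prelim}

We write $\T=\T_{g,n}$ and regard it as a bounded domain in $\C^\nu$, where
$\nu=3g-3+n$. The mapping class group is denoted by $\Mod$.

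\subsection*{Teichm\"uller geodesics} \cite{GL}, \cite{Hub}
Let $\pi:Q\T\to\T$ be the cotangent bundle. Its fiber $Q(X)$ is the space of
integrable holomorphic quadratic differentials on $X$, with the norm
$\|q\|=\int_X|q|$. A nonzero $q$ determines a unit tangent vector
$\mu_q=[\bar q/|q|]$, which depends continuously on $q$. For $\phi\in Q(X)$,
the derivative of the norm at $q$ in the direction $\phi$ is $\re\phi(\mu_q)$,
and
\begin{equation}\label{eq:dual}
\re\phi(\mu_q)\le\|\phi\|,\qquad\text{with equality if and only if }
\phi\in\R_{\ge0}\,q .
\end{equation}
It follows that, for any real subspace $T'\subset T_X\T$,
\begin{equation}\label{eq:inj}
q\mapsto\re q|_{T'}\quad\text{is injective on }\{q:\mu_q\in T'\}\cup\{0\}.
\end{equation}
Indeed, if $q$ and $q'$ have the same restriction, then
$\|q\|=\re q'(\mu_q)\le\|q'\|$, and by symmetry equality holds.

The group $\GL$ acts continuously on $Q\T$, and its nonzero orbits project to
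Teichm\"uller disks. With $g_t=\mathrm{diag}(e^t,e^{-t})$, the path
$\pi(g_tq)$ is the geodesic with initial velocity $\mu_q$. Put
$\exp_X(q)=\pi(g_{\|q\|}q)$ for $q\in Q(X)$. By Teichm\"uller's theorem
geodesics are unique, and
\[
\Exp:Q\T\to\T\times\T,\qquad \Exp(q)=(X,\exp_Xq),
\]
is a homeomorphism.

A closed, totally geodesic complex submanifold $M$ contains the Teichm\"uller
disk through any two of its points. Its Kobayashi metric is therefore the
restriction of the Teichm\"uller metric~\cite{Roy}. So its holomorphic and
antiholomorphic automorphisms are isometries, and its real forms are totally
geodesic.

\begin{examples}~\\
1. A geodesic is a real form of the Teichm\"uller disk containing it.\\
2. The Teichm\"uller space of a bordered or non-orientable surface is a real
form of the Teichm\"uller space of its double.\\
3. Covering constructions carry these examples into higher genus.
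\end{examples}

\subsection*{Period coordinates} \cite{Vee}, \cite{Dum}
Prescribing the orders of $q\neq0$ at its zeros and at the punctures divides
$Q\T\setminus0$ into finitely many locally closed complex submanifolds, the
\emph{strata}. Let $\widehat X$ be the closed, possibly disconnected, double
cover on which $q=\omega^2$, and let $\Sigma$ be the preimage of the zeros and
punctures. The anti-invariant class
\[
z=x+iy=[\omega]\in H^1_-(\widehat X,\Sigma;\C)
\]
is a local holomorphic coordinate on the stratum. The real classes $x$ and $y$
record the two measured foliations of $q$, and $\GL$ acts linearly on the pair
$(x,y)$. We write $q_\lambda$, for $\im\lambda>0$, for the differential in the
orbit of $q$ with periods $x+\lambda y$. Thus $q_i=q$, and the differentials
$q_{is}$, $s>0$, lie over the geodesic of $q$. The flow $g_t$ is generated by
the vector field $\bar z$.

Let $p$ be the map to absolute cohomology, and define the complex bilinear
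intersection pairing $\la a,b\ra=\frac12\int_{\widehat X}p(a)\wedge p(b)$. For
$w$ tangent to the stratum at $q$,
\begin{equation}\label{eq:liouville}
\|q\|=\la x,y\ra=\tfrac i2\la z,\bar z\ra,\qquad
q(d\pi(w))=\tfrac i2\la z,w\ra .
\end{equation}
To see the second formula, represent $w$ by a closed anti-invariant form
$\eta$ vanishing near $\Sigma$. Then $d\pi(w)$ is the class of
$\eta^{0,1}/\omega$.

The next two lemmas are standard in substance; compare~\cite{Dum}
and~\cite{For}.

\begin{lem}\label{lem:vertical}
Let $w$ be tangent to a stratum at $q$, with $d\pi(w)=0$, so that $w$ is given
by some $\phi\in Q(X)$. Then $\phi/2\omega$ is a holomorphic form representing
$p(w)$. Consequently $\ker d\pi$ is isotropic, $p$ is injective on it, and the
Hermitian form $\frac i2\la w,\bar w\ra$ is positive definite on it.
\end{lem}

\begin{proof}
Tangency to the stratum forces $\phi$ to have order at least $k-1$ at a zero
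of $q$ of order $k$, and order at least that of $q$ at a puncture. Hence
$|\phi|^2/|q|$ is integrable and $\phi/2\omega$ is holomorphic. Now
differentiate the absolute periods of $\sqrt{q+\epsilon\phi}$.
\end{proof}

\begin{lem}\label{lem:exp}
The restriction of $\Exp$ to each stratum is a real-analytic embedding.
\end{lem}

\begin{proof}
It is analytic and a homeomorphism onto its image. Let $w=u+iv$ lie in the
kernel of its derivative at $q$. Put $t=\|q\|$, and let $\dot t$ be the
derivative of the norm along $w$. Then $d\pi(w)=0$ and
$d\pi(g_tw)=-\dot t\,\mu_{g_tq}$. By \eqref{eq:liouville},
$\re q(d\pi(w))=-\frac12(\la x,v\ra+\la y,u\ra)$, which is invariant under
$g_t$. Hence $\dot t=0$, and Lemma~\ref{lem:vertical} applies to both $w$ and
$g_tw=e^tu+ie^{-t}v$.

It follows that the harmonic representative of $p(v)$ has energy $2\la u,v\ra$
on the double cover of $q$, and energy $2e^{2t}\la u,v\ra$ on that of $g_tq$.
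Write the first representative as
$\im(\phi/2\omega)=a\re\omega+b\im\omega$, and use it as a competitor on the
second surface. We get
\[
e^{2t}\int(a^2+b^2)\,|\omega|^2\le\int(e^{-2t}a^2+e^{2t}b^2)\,|\omega|^2 .
\]
So $a=\im(\phi/2q)$ vanishes and $\phi\in\R q$. Since $\dot t=0$, we have
$\phi=0$.
\end{proof}

\subsection*{Orbit closures}
By an \emph{orbit closure} we mean the closure $\OO$ of a set
$\Mod\cdot\GL\cdot q$ in its stratum, and we then call $q$ \emph{generic} in
$\OO$.

\begin{thm}[Eskin--Mirzakhani--Mohammadi \cite{EM}, \cite{EMM}; Filip
\cite{Fil}]\label{thm:emm}
There are countably many orbit closures. In period coordinates, each is
locally a finite union of complex linear subspaces of one dimension, defined
over $\R$. Its quotient by $\Mod$ is an algebraic variety, in which
$\{\|q\|\le1\}$ has finite volume for a flat Lebesgue measure.
\end{thm}

Generic points are smooth points of $\OO$, because the singular locus is
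closed and invariant. At a smooth point $q$, the tangent space is the
complexification $E_\C$ of a real space $E=E_q$, and these spaces form a flat
bundle. Put
\[
P=\R x\oplus\R y\subset E,\qquad W=E\cap\ker p .
\]
The pairing is nondegenerate on $E/W$ by~\cite{AEM}. Let $G_q$ be the group of
automorphisms of $E$ that preserve the pairing and the plane $P$, and fix $W$
pointwise.

\begin{thm}[Eskin--Filip--Wright \cite{EFW}]\label{thm:efw}
The group $G_q$ is the identity component of the algebraic hull of the action
of $\GL$ on $E$ by parallel transport. In particular, a measurable invariant
subbundle of a bundle built from $E$ by sums, duals and tensor products has
$G_q$-invariant fiber at almost every $q$. The monodromy of $E/W$ is Zariski
dense in $\Sp(E/W)$.
\end{thm}

For the last assertion see also~\cite{Fil2}. These theorems are stated in the
references for Abelian differentials, and they persist on finite covers of an
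orbit closure. As usual, we apply them to the surfaces $(\widehat X,\omega)$.
Marked points can be turned into zeros by a further branched cover, which
preserves $E$, $P$ and $W$ and rescales the pairing.

\subsection*{Orbit closures with large fibers}
The following criterion is essentially that of~\cite{MMW}; see also~\cite{Wri}
and~\cite{AW}. We prove the form that we need.

\begin{lem}\label{lem:M}
Let $\OO$ be an orbit closure of complex dimension $2m$ such that $d\pi$ has
rank $m$ at its smooth points. Near any smooth point, $\OO$ coincides with
$QM=\Exp^{-1}(M\times M)$ for a closed, totally geodesic complex submanifold
$M$ of dimension $m$. The fibers $Q_XM$ are linear subspaces, and restriction
of covectors is a biholomorphism $QM\to T^*M$.
\end{lem}

\begin{proof}
By algebraicity, the closure of $\OO$ in $Q\T$ is an analytic set. Let $\QQ$
be its irreducible component through the given point. It is $\GL$-invariant,
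since that group is connected. Its image $M=\pi(\QQ)$ is its intersection with
the zero section, so $M$ is a closed irreducible analytic set of dimension
$m$.

Let $X\in M$, and let $B$ be an irreducible component of the fiber $\QQ_X$.
Then $\dim B\ge m$, and $\exp_X$ is a closed topological embedding of $B$ in
$M$. Hence $\dim B=m$. The manifold
$M_{\rm reg}\setminus\exp_X(B_{\rm sing})$ is connected, because the closed
set removed has real codimension at least two. By invariance of domain,
$\exp_X(B)$ meets it in a nonempty open and closed subset. So $\exp_X(B)=M$.
It follows that $\QQ_X=B$, that $\QQ=\Exp^{-1}(M\times M)$, and that $M$ is
totally geodesic.

Recall that an injective holomorphic map from a pure-dimensional analytic set
to a complex manifold of the same dimension is a biholomorphism onto an open
set. If $X$ is a smooth point of $M$, then by \eqref{eq:inj} this applies to
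$\QQ_X\to T_X^*M$. By homogeneity the map is onto and its inverse is linear,
so $\QQ_X$ is a linear space. Every other fiber is irreducible of dimension
$m$ and contains a limit of these spaces, so it is linear too.

Given any $X\in M$, a basis of $\QQ_X\subset T^*_X\T$ defines a linear map
$f:\C^\nu\to\C^m$. We claim that $f|_M$ is injective near $X$. If not, the
directions of the short geodesics joining points with equal image subconverge
to a vector $\mu_q\in\ker f$ with $0\ne q\in\QQ_X$. This is impossible, as
$q(\mu_q)\neq0$. So $M$ is smooth at $X$. Finally, the holomorphic bijection
$\QQ\to T^*M$ is a biholomorphism.
\end{proof}

We call the submanifolds $M$ given by Lemma~\ref{lem:M} \emph{algebraic}. We
write $Q^\circ M$ for the intersection of $QM$ with the stratum of $\OO$, and
$Q^\circ_X$ for its fiber over $X$. The set $Q^\circ M$ is the complement of a
proper analytic subset of $QM$.

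\section{Convex sets and orbit closures}\label{sec:convex}

In this section we place a convex set inside a complex submanifold of the
expected dimension.

\begin{thm}\label{thm:local}
Let $C\subset\T$ be a convex set with more than one point. Then $C$ contains a
nonempty real-analytic submanifold $N_0$ of $\T$ such that
\begin{itemize}
\item[$(*)$] for $X\in N_0$ and $Y\in C\setminus\{X\}$, the complete geodesic
through $X$ and $Y$ lies in $N_0$ near $X$,
\end{itemize}
and such that one of the following holds.
\begin{itemize}
\item[(a)] $N_0$ is open in a geodesic or in a Teichm\"uller disk.
\item[(b)] $N_0$ is open in an algebraic totally geodesic submanifold $M$ of
complex dimension $m\ge2$.
\item[(c)] $N_0$ is totally real, of real dimension $m$, in such an $M$. There
is a connected real-analytic submanifold $U$ of real dimension $2m$ in a
period chart of $Q^\circ M$, which submerses onto $N_0$ and is locally
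invariant under diagonal matrices. For $q\in U$ over $X$ we have
$\mu_q\in T_XN_0$ and $q(T_XN_0)\subset\R$.
\end{itemize}
\end{thm}

\subsection*{Outline of the proof}
The geodesics of a submanifold $N_0\subset C$ of maximal dimension give a
manifold $U$ of quadratic differentials. Since the geodesic flow merely
rescales the two foliations, the tangent spaces of $U$ vary polynomially along
a geodesic. The kernel of $d\pi$ varies transcendentally, and yet it meets
each of these tangent spaces in half its dimension. The following proposition
shows that such intersections must be forced by dimension. It is proved at the
end of the section.

\begin{prop}\label{prop:poly}
Let $q$ be generic in an orbit closure with tangent space $E_\C$, and put
$K=E_\C\cap\ker d\pi_q$. Let $w_1,\dots,w_k:\C\to E_\C$ be polynomial maps,
let $S_\lambda$ be the complex span of the $w_j(\lambda)$, and put $S=S_i$.
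Suppose that $\dim_\C d\pi_{q_{is}}(S_{is})=m$ for all real $s$ near $1$.
\begin{enumerate}
\item If $m=0$, then $S\subset\C z$.
\item If $S\supset P_\C$ and $\dim_\C(S\cap K)\ge2$, then $S+K=E_\C$.
\end{enumerate}
\end{prop}

\subsection*{Proof of Theorem~\ref{thm:local}}
There are three steps.

\smallskip
\noindent\textbf{1.} \emph{The convex set gives a symplectic manifold of
differentials.}

\noindent\textbf{2.} \emph{The intersection pairing separates the complex and
real cases.}

\noindent\textbf{3.} \emph{The orbit closure of the manifold has large
fibers.}

\medskip
\noindent\textbf{Step 1.}
Let $N_0\subset C$ be an embedded real-analytic submanifold of $\T$ of the
largest possible dimension $d$. Then $d\ge1$. Fix $Y\in C$, and put
$q(X)=\Exp^{-1}(X,Y)$ for $X\in N_0\setminus\{Y\}$. On a dense open set, this
continuous map locally takes values in one stratum, and there it is analytic
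by Lemma~\ref{lem:exp}. If $\mu_{q(X)}\notin T_XN_0$ at a point of that set,
then $(X',t)\mapsto\pi(g_tq(X'))$ is an analytic immersion near $(X,0)$. Its
values for small $t>0$ lie in $C$, contrary to the choice of $d$. By
continuity, the vector field $\mu_{q(X)}$ is tangent to $N_0\setminus\{Y\}$
everywhere.

By Peano's theorem, this field has an integral curve in $N_0$ through each
$X\neq Y$. The curve has unit speed and is always tangent to the geodesic
towards $Y$, so its distance to $Y$ decreases at unit rate. It is therefore
part of the geodesic through $X$ and $Y$. This proves $(*)$, which is
inherited by open subsets of $N_0$.

Choose a small connected open subset $U$ of $\Exp^{-1}(N_0\times N_0)$ lying
in a period chart of one stratum. By Lemma~\ref{lem:exp} it is an analytic
submanifold of dimension $2d$, and $\pi:U\to N_0$ is a submersion. By $(*)$,
both endpoints of $\Exp(q)$ can be moved along their geodesic within $N_0$.
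Hence $z$ and $\bar z$ are tangent to $U$, so $U$ is locally invariant under
diagonal matrices, and $\mu_q\in TN_0$ for $q\in U$.

We shrink $U$ three times. First, the analytic map $U\to T^*N_0$ given by
$q\mapsto\re q|_{TN_0}$ is injective by \eqref{eq:inj}, so we may assume that
it is a local diffeomorphism. By \eqref{eq:liouville}, it pulls back the
canonical symplectic form to a constant multiple of
\[
\Omega(u+iv,u'+iv')=\im\la u+iv,u'+iv'\ra=\la u,v'\ra+\la v,u'\ra .
\]
So $\Omega$ is nondegenerate on $TU$. Second, we may assume that
\[
m=\dim_\C(T_XN_0+iT_XN_0)
\]
is constant on $\pi(U)$. Third, each of the countably many orbit closures
either contains $U$ or meets it in a null set. Hence almost all $q\in U$ are
generic in one and the same orbit closure $\OO\supset U$. We may assume that
near $U$ the set $\OO$ is a single linear space $E_\C$.

Replace $N_0$ by $\pi(U)$. If $m=1$, then $N_0$ is a real curve or a
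holomorphic curve, and it contains a geodesic arc. Near that arc it agrees
with the geodesic or with its Teichm\"uller disk, and we obtain (a). From now
on $m\ge2$.

\medskip
\noindent\textbf{Step 2.}
We claim that one of the following holds at every $q\in U$:
\[
\text{(B)}\quad iz\in T_qU,\qquad\qquad
\text{(C)}\quad\re\la z,w\ra=0\ \text{ for all }w\in T_qU .
\]
Each condition defines a closed analytic subset of $U$. So it suffices to show
that each generic $q$ satisfies one of them; one of the two subsets is then
all of $U$.

Let $q$ be generic and $V=T_qU$. For $s$ near $1$, the tangent space of $U$ at
$q_{is}$ is $\{u+isv:u+iv\in V\}$. Hence
\[
L_s=\{u+iv\in V: d\pi_{q_{is}}(u+isv)=0\}
\]
has dimension $d$. It is Lagrangian for $\Omega$ by Lemma~\ref{lem:vertical}.
The same lemma shows that for $u+iv\in L_s$,
\[
0=\re\la x+isy,u+isv\ra=\la x,u\ra-s^2\la y,v\ra .
\]
Define $j^\pm=u^\pm+iv^\pm\in V$ by requiring
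\[
\Omega(j^+,u+iv)=\la x,u\ra,\qquad\Omega(j^-,u+iv)=\la y,v\ra
\]
for all $u+iv\in V$. Then $j^+-s^2j^-$ is $\Omega$-orthogonal to $L_s$, so it
belongs to $L_s$. In other words, the polynomial
\[
w(\lambda)=(u^++\lambda^2u^-)+\lambda\,(v^++\lambda^2v^-)
\]
lies in $\ker d\pi_{q_\lambda}$ for $\lambda=is$. Its coefficients lie in $E$.
Proposition~\ref{prop:poly}(1) now gives $j^+-j^-=cz$ for some $c\in\C$, and
so
\[
\re\la z,w\ra=\Omega(cz,w)\qquad\text{for all }w\in V .
\]
Taking $w=\bar z$ gives $0=-2\|q\|\re c$. If $c\ne0$ then (B) holds, and if
$c=0$ then (C) holds. This proves the claim.

In case (B), $U$ is locally invariant under rotations, so $i\mu_q\in T_XN_0$
for each $q\in U$ over $X$. By \eqref{eq:dual} and invariance of domain, the
vectors $\|q\|\mu_q$ fill an open subset of $T_XN_0$. Thus $T_XN_0$ is a
complex subspace, $d=2m$, and $\dim_\C(V+iV)\ge d=2m$.

In case (C), taking the exterior derivative shows that
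$\re\la\cdot,\cdot\ra$ vanishes on $V$. So the pairing restricts to $i\Omega$
on $V$. A real basis of $V$ then has an invertible Gram matrix, and is
therefore independent over $\C$. Thus $\dim_\C(V+iV)=2d\ge2m$.

\medskip
\noindent\textbf{Step 3.}
Let $q\in U$ be generic, let $u_j+iv_j$ be a real basis of $V$, and put
$w_j(\lambda)=u_j+\lambda v_j$. In the notation of
Proposition~\ref{prop:poly}, $d\pi_{q_{is}}(S_{is})$ is the complex span of a
tangent space of $N_0$, so it has dimension $m$. The space $S=V+iV$ contains
$z$ and $\bar z$. By Step 2,
\[
\dim_\C(S\cap K)=\dim_\C S-m\ge m\ge2 .
\]
Hence $S+K=E_\C$, and $d\pi_q$ has rank $m$ on $E_\C$.

This applies also to $q_{is}$ for $s$ near $1$. By analytic continuation in
$\lambda$, the rank is at most $m$ along the whole orbit of $q$. By density it
is at most $m$ at every smooth point of $\OO$. At such a point,
Lemma~\ref{lem:vertical} gives
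\[
\dim_\C E_\C-m\le\dim_\C K\le\tfrac12\dim_\C(E/W)_\C .
\]
Since $\dim_\C E_\C\ge\dim_\C S\ge2m$, we conclude that $\dim_\C E_\C=2m$,
that $W=0$, and that the rank is exactly $m$.

Lemma~\ref{lem:M} now provides an algebraic $M$ of dimension $m$ with
$U\subset Q^\circ M$ and $N_0\subset M$. In case (B) we have $d=2m$, which is
(b). In case (C) we have $2m\le2d=\dim_\C S\le2m$, so $d=m$ and $N_0$ is
totally real. Condition (C) and \eqref{eq:liouville} say that $q$ is real on
$T_XN_0$. This is (c).\qed

\begin{proof}[Proof of Proposition~\ref{prop:poly}]
Let $\OO$ be the orbit closure. For a smooth point $q'\in\OO$, identify the
tangent spaces along the orbit of $q'$ by parallel transport, and consider
\[
Z_{q'}=\bigl\{\bigl(z(gq'),\ \ell\circ d\pi_{gq'}\bigr)\bigr\}
\subset E_\C\times\Hom(E_\C,\C^\nu).
\]
Here $g$ ranges over $\GL$, and $\ell$ over all complex linear maps
$T_{\pi(gq')}\T\to\C^\nu$. Fix an integer $r$, and let $I_{q'}$ be the space
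of complex polynomials of degree at most $r$ that vanish on $Z_{q'}$.

This family of spaces is invariant under $\GL$ and $\Mod$. For fixed $g$ and
$\ell$, the corresponding point of $Z_{q'}$ moves continuously with $q'$. So
the family has closed graph, and $\dim I_{q'}$ is upper semicontinuous. As $q$
is generic, the dimension is minimal at $q$. On the invariant open set where
it is minimal, the spaces $I_{q'}$ form a continuous bundle. By
Theorem~\ref{thm:efw}, $I_{q'}$ is $G_{q'}$-invariant for almost every $q'$,
and by continuity $I_q$ is $G_q$-invariant. This holds for every $r$.

Consider the minors of size $m+1$ of the matrix
$(Aw_1(\lambda),\dots,Aw_k(\lambda))$, where $A\in\Hom(E_\C,\C^\nu)$. They
vanish for $A=\ell\circ d\pi_{q_\lambda}$ when $\lambda=is$ with $s$ near $1$,
and hence whenever $\im\lambda>0$. Every point of the orbit of $q$ has periods
$\alpha(x+\lambda y)$ with $\alpha\in\C^*$, and $\ker d\pi$ does not depend on
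$\alpha$. So after homogenizing in $\lambda$, the minors become elements of
$I_q$ for large $r$. If $h\in G_q$ fixes $P$ pointwise, then it fixes $z$, and
the invariance of $I_q$ shows that the minors vanish at $(z,d\pi_q\circ h)$.
That is,
\begin{equation}\label{eq:rank}
\dim_\C d\pi_q(hS)\le m .
\end{equation}

Write $E=P\oplus H\oplus W$, where $H\oplus W$ is the orthogonal complement of
$P$ for the pairing. Let $\xi\in\mathfrak{sp}(H)\oplus\Hom(H,W)$, extended by
zero on $P\oplus W$. By \eqref{eq:rank}, the maps
$d\pi_q\circ e^{\epsilon\xi}|_S$ have constant rank $m$ for small $\epsilon$.
So each $w\in S\cap K$ extends to a smooth path $w_\epsilon\in S$ with
$e^{\epsilon\xi}w_\epsilon\in K$. Differentiating gives
\[
\xi w\in S+K .
\]

By Lemma~\ref{lem:vertical}, $K\cap(P\oplus W)_\C=\C z$. So if $w\in S\cap K$
is not in $\C z$, it has a nonzero component in $H_\C$. In that case $H\ne0$,
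and the vectors $\xi w$ span $(H\oplus W)_\C$ over $\C$. Therefore
$(H\oplus W)_\C\subset S+K$, which proves (2). In (1) we have $S\subset K$, and
the isotropic space $K$ cannot contain a nonzero symplectic space $H_\C$. So
no such $w$ exists.
\end{proof}

\section{Real forms}\label{sec:real}

We now construct the involution, and then deduce Theorem~\ref{thm:main}.

\begin{thm}\label{thm:real}
In case {\rm(c)} of Theorem~\ref{thm:local}, some nonempty open subset of
$N_0$ is open in a real form of $M$.
\end{thm}

\subsection*{Outline of the proof}
In case (c), the norm of $Q_XM$ is symmetric to first order across a real
subspace. This is an identity between the period map and its mirror image.
Both are infinitely branched, and we show that the identity can survive
analytic continuation only if they differ by a linear map. The Schwarz
reflection in $N_0$ is then an isometry, and we extend it along geodesics.

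\subsection*{Branching of the periods}
Let $M$ be an algebraic totally geodesic submanifold of dimension $m\ge2$. For
$q\in Q^\circ_X$, the space $K_q=dz(Q_XM)\subset E_\C$ has half the dimension
of $E_\C$. By Lemma~\ref{lem:vertical}, $W=0$ and $K_q$ is a positive
Lagrangian subspace containing $z(q)$. Analytic continuation of $z$ along a
loop in $Q^\circ M$ changes it by an element of $\Sp(E)$.

\begin{prop}\label{prop:mono}
For $X$ outside a proper analytic subset of $M$, the monodromy of $z$ on
$Q_X^\circ$ is Zariski dense in $\Sp(E)$.
\end{prop}

\begin{proof}
Pass to the quotient by a torsion-free subgroup of finite index in $\Mod$. The
images of $Q^\circ M$ and $M$ are algebraic varieties. Over a smooth Zariski
open subset of the base, the projection between them is a topological fiber
bundle~\cite{Ver} with connected fibers $Q_X^\circ$. So the monodromy group of
a fiber is normal in that of the total space, which is Zariski dense by
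Theorem~\ref{thm:efw}. The group of the fiber is therefore either Zariski
dense or contained in $\{\pm1\}$.

Suppose the latter. Then $q\mapsto K_q$ is a single-valued holomorphic map
from $Q^\circ_X$ to Siegel space, which is a bounded domain. By the theorems
of Riemann and Liouville, it has a constant value $K$. So $z$ is a two-valued
local biholomorphism from $Q^\circ_X$ to $K$, and $\|q\|$ is a positive
definite Hermitian form in $z$. Let $z_1,z_2$ be independent linear forms on
$K$. The functions $z_1^2$, $z_1z_2$ and $z_2^2$ are single-valued, bounded by
a multiple of $\|q\|$, and homogeneous of degree one. So they are linear forms
on $Q_XM$. Since $(z_1z_2)^2=z_1^2z_2^2$, they are proportional. Then
$z_1/z_2$ is constant, a contradiction.
\end{proof}

\begin{remark}
When $M=\T$, two simple zeros can collide as in $(\zeta^2-t)\,d\zeta^2$, and a
period acquires a term $t\log t$. Such terms are responsible for the roughness
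used in~\cite{Ant1}. Proposition~\ref{prop:mono} takes their place on a
general $M$, where we do not know which collisions occur.
\end{remark}

We call the points $X$ in Proposition~\ref{prop:mono} \emph{good}.

\begin{prop}\label{prop:mirror}
Fix a period chart of $Q^\circ M$. There is a countable set $\mathcal I$ of
involutions of $E$, each reversing the sign of the pairing, with the following
property. Let $X$ be good, let $Q_XM=R\oplus iR$ for a real subspace $R$, and
let $q_0\in R$ lie in the chart. Suppose that $\phi(\mu_q)\in\R$ for all
$\phi\in R$ and all $q\in R$ near $q_0$. Then
$\overline{z(q_0)}\in\C\,\tau z(q_0)$ for some $\tau\in\mathcal I$.
\end{prop}

\begin{proof}
Let $\kappa$ be the conjugation of $Q_XM$ fixing $R$, and put
$z^*(q)=\overline{z(\kappa q)}$. This function is holomorphic near $q_0$ and
equals $\bar z$ on $R$. Differentiating $\|q\|=\frac i2\la z,\bar z\ra$ gives
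$\phi(\mu_q)=i\la dz(\phi),\bar z\ra$. So the hypothesis says that
\begin{equation}\label{eq:mirror}
\la dz,z^*\ra=\la z,dz^*\ra
\end{equation}
along $R$ near $q_0$. It follows that \eqref{eq:mirror} holds near $q_0$ as an
identity of holomorphic $1$-forms on $Q_XM$.

Both $z$ and $z^*$ continue analytically over the Zariski open set
$D=Q_X^\circ\cap\kappa Q^\circ_X$. Let $\rho$ and $\rho^*$ be their
monodromies, so that $\rho^*(\gamma)=\rho(\kappa\gamma)$. Since $\pi_1(D)$
surjects onto $\pi_1(Q^\circ_X)$, both have Zariski dense image in $\Sp(E)$.
Let $\mathfrak h$ be the Lie algebra of the Zariski closure of the image of
$(\rho,\rho^*)$. By Goursat's lemma, $\mathfrak h$ is either
$\mathfrak{sp}(E)\oplus\mathfrak{sp}(E)$ or the graph of an automorphism.

\smallskip
\noindent\emph{The two monodromies are conjugate.}
The bilinear forms $b$ on $E_\C$ with $b(dz,z^*)=b(z,dz^*)$ form a nonzero
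space, which is invariant under $(\rho,\rho^*)$. If $\mathfrak h$ were the
direct sum, this space would contain every form, by irreducibility. Then
$dz\otimes z^*=z\otimes dz^*$, so $K_q=\C z$, contrary to $m\ge2$.

Thus $\mathfrak h$ is the graph of conjugation by a real linear map $\tau$
that preserves or reverses the pairing, and $\tau$ is unique up to sign. The
image of $(\rho,\rho^*)$ normalizes $\mathfrak h$, so
\[
\rho^*(\gamma)=\pm\,\tau\rho(\gamma)\tau^{-1}\qquad\text{for all }\gamma.
\]
This image is a finitely generated subgroup of $\Lambda\times\Lambda$, where
$\Lambda$ is the countable monodromy group of $Q^\circ M$. So $\tau$ belongs
to a countable set that does not depend on $X$, $R$ or $q_0$.

\smallskip
\noindent\emph{The map $\tau$ respects the Hodge structures.}
The spaces $K_q$ and $K_q^*=\overline{K_{\kappa q}}=dz^*(Q_XM)$ define real
variations of Hodge structure of weight one over $D$, with monodromies $\rho$
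and $\rho^*$. By Lemma~\ref{lem:vertical}, they are direct summands of the
first cohomology of two families of curves: the double covers for $q$, and the
complex conjugates of the double covers for $\kappa q$. On a cover of $D$ of
degree at most two, $\tau$ is a flat homomorphism between them. By Schur's
lemma it spans the space of flat homomorphisms. The theorem of the fixed
part~\cite[Theorem 7.22]{Sch} states that the Hodge components of a global
flat section are flat. As $\tau$ is real, it must have type $(0,0)$, that is,
$\tau K_q=K_q^*$. The form $\frac i2\la w,\bar w\ra$ is positive on $K_q$ and
negative on $K_q^*$, so $\tau$ reverses the pairing.

\smallskip
\noindent\emph{The two period maps are proportional.}
Put $z'=\tau^{-1}z^*$. Then $z'$ and $dz'$ take values in $K_q$. Let
$\mathcal B$ be the space of bilinear forms $b$ with
\[
b(dz,z')=b(z,dz').
\]
It is invariant under $\rho$, and hence under $\Sp(E)$. It contains the
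pairing, for which both sides vanish. By \eqref{eq:mirror} it also contains
$b_0=\la\cdot,\tau\,\cdot\ra$. At $q_0$ we have
$b_0(z,z')=\la z,\bar z\ra\neq0$ and $\la z,z'\ra=0$, so $b_0$ is not a
multiple of the pairing. The space of all bilinear forms is the sum of three
inequivalent irreducible representations: the symmetric forms, the primitive
alternating forms, and the line of the pairing. Hence either $b_0$ is
alternating and $\mathcal B$ contains all alternating forms, or $\mathcal B$
contains all symmetric forms.

In the first case $z\wedge z'\ne0$ near $q_0$, and
$dz\wedge z'=z\wedge dz'$. Wedging with $z$ shows that $K_q$ is spanned by $z$
and $z'$. Their derivatives lie in $K_q$, so $K_q$ is constant. It is then
invariant under $\rho$, which is impossible.

So we are in the second case, and $dz\cdot z'=z\cdot dz'$ in the symmetric
algebra of $E_\C$. Evaluate this on a vector $\phi$ with
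$dz(\phi)\notin\C z$. Unique factorization gives $z'=cz$ for a function $c$,
and substituting back gives $dc=0$. Therefore $\bar z=c\tau z$ on $R$ near
$q_0$, and so $z=|c|^2\tau^2z$ there. These values of $z$ span $E_\C$, since
their span is invariant under $\rho$. Thus $\tau^2=|c|^{-2}$. As $\tau^2$
preserves the pairing, $\tau^2=1$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:real}}
We first show that $U$ is linear. For $X\in N_0$ put
\[
R_X=\{\phi\in Q_XM:\phi(T_XN_0)\subset\R\}.
\]
Since $T_XM=T_XN_0\oplus iT_XN_0$ and $Q_XM\cong T_X^*M$, we have
$Q_XM=R_X\oplus iR_X$. By (c), the fiber of $U$ over $X$ is an open subset of
$R_X$, and $\phi(\mu_q)$ is real for $q$ in this fiber and $\phi\in R_X$.
Almost every point of $N_0$ is good, because $N_0$ is totally real of maximal
dimension. By Proposition~\ref{prop:mirror}, almost every $q\in U$ satisfies
one of the countably many analytic equations $\bar z\wedge\tau z=0$ with
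$\tau\in\mathcal I$. So a single $\tau$ works on all of $U$.

Fix $q\in U$. Then $\tau$ preserves $P$, say $\tau x=a_1x+a_2y$ and
$\tau y=b_1x+b_2y$. For all $s$ near $1$, the vector $\tau(x+isy)$ is
proportional to $x-isy$. This means that
\[
a_2+isb_2=-isa_1+s^2b_1 ,
\]
so $a_2=b_1=0$ and $b_2=-a_1$. Hence $\tau z=\pm\bar z$, and the sign is
constant on $U$. After changing the sign of $\tau$ if necessary, $U$ is an
open subset of the fixed locus of the antiholomorphic involution
$z\mapsto\tau\bar z$ of $E_\C$. This involution preserves the norm
$\frac i2\la z,\bar z\ra$, because $\tau$ reverses the pairing.

Next we produce a local isometry. Fix $X\in N_0$, and let $\iota$ be the
Schwarz reflection in $N_0$, defined on a connected invariant neighborhood of
$X$ in $M$. Its lift to $QM\cong T^*M$ is given by
$(\hat\iota q)(v)=\overline{q(d\iota(v))}$. The lift is antiholomorphic and
fixes $U$ over that neighborhood. Since $U$ is totally real of maximal
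dimension, $\hat\iota$ agrees with $z\mapsto\tau\bar z$ near a point of $U$,
and preserves the norm there. Both $\|q\|$ and $\|\hat\iota q\|$ are analytic
on the connected dense set where $q$ and $\hat\iota q$ lie in $Q^\circ M$. So
they agree wherever they are defined. The norm on $QM$ is dual to the
Teichm\"uller norm on $TM$, so $\iota$ is an isometry near $X$.

Finally we extend $\iota$. Let $\kappa$ be the restriction of $\hat\iota$ to
$Q_XM$. The map
\[
\sigma=\exp_X\circ\,\kappa\circ\exp_X^{-1}:M\to M
\]
is a continuous involution. It agrees with $\iota$ near $X$, since by
\eqref{eq:dual} the isometry $\iota$ carries the geodesic of $q$ to that of
$\kappa q$. Let $D=Q_X^\circ\cap\kappa Q_X^\circ$. By Lemma~\ref{lem:exp},
$\sigma$ is real-analytic on the connected open set $\exp_X(D)$. So it is
antiholomorphic there.

The complement of $D$ in $Q_XM\setminus\{0\}$ is a finite union of manifolds
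of real dimension at most $2m-2$, each contained in a stratum, and $\exp_X$ is
smooth on each. So the closed set $M\setminus\exp_X(D)$ has
$(2m-1)$-dimensional Hausdorff measure zero. Such sets are removable for
bounded holomorphic functions~\cite{Shi}. Hence $\sigma$ is antiholomorphic on
$M$. Its fixed locus is a real form that agrees with $N_0$ near $X$.\qed

\subsection*{Proof of Theorem~\ref{thm:main}}
Let $C$ be convex; we may assume that it has more than one point. By
Theorems~\ref{thm:local} and~\ref{thm:real}, $C$ contains a submanifold $N_0$
satisfying $(*)$ which is open in a set $N$, where $N$ is a closed, totally
geodesic complex submanifold or a real form of one. By $(*)$, each point of
$C$ lies on a complete geodesic through two points of $N_0$. So $C\subset N$,
and $C$ has nonempty interior in $N$. Each point of $N$ also lies on a
complete geodesic through two points of $N_0$. So if $C$ is totally geodesic,
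then $C=N$.\qed

\section{Finiteness}\label{sec:finite}

It remains to count the real forms of an algebraic totally geodesic
submanifold $M$ of dimension at least two. Fix a torsion-free subgroup $\Mod'$
of finite index in $\Mod$, and let $\Gamma$ be the stabilizer of $M$ in
$\Mod'$. The translates of $M$ are the irreducible components of an analytic
set, so they form a locally finite family. The manifold $M/\Gamma$ is the
normalization of an algebraic subvariety of $\T/\Mod'$, so it is
quasi-projective.

\begin{prop}\label{prop:aut}
The group $\Aut^\pm(M)$ of holomorphic and antiholomorphic automorphisms of
$M$ acts properly discontinuously, and contains $\Gamma$ with finite index.
\end{prop}

\begin{proof}
Since $M$ is Kobayashi hyperbolic, $\Aut^\pm(M)$ is a Lie group acting
properly~\cite{Kob}. A one-parameter subgroup lifts to a holomorphic flow on
$QM\cong T^*M$ that preserves the norm. In a period chart, its generator $\xi$
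satisfies $\la\xi(z),\bar z\ra+\la z,\overline{\xi(z)}\ra=0$. Polarizing, we
get
\[
\la\xi(z),\bar w\ra=-\la z,\overline{\xi(w)}\ra
\]
for all $z$ and $w$ in the chart. Hence $\xi$ is linear. As $\xi$ is defined
on all of $Q^\circ M$, this linear map commutes with the monodromy. By
Proposition~\ref{prop:mono} it is a scalar. So $\xi$ is tangent to the fibers,
and the subgroup is trivial. Thus $\Aut^\pm(M)$ is discrete.

Push the symplectic volume of the unit ball bundle of $T^*M$ forward to $M$.
The resulting measure is invariant under $\Aut^\pm(M)$ and positive on
nonempty open sets. By \eqref{eq:liouville}, the symplectic volume is a flat
Lebesgue measure in period coordinates. So $M/\Gamma$ has finite measure, by
Theorem~\ref{thm:emm}. Some nonempty open subset of $M$ is disjoint from all
its translates by nontrivial elements of $\Aut^\pm(M)$, and it follows that
the index of $\Gamma$ is finite.
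\end{proof}

\subsection*{Proof of Theorem~\ref{thm:finite}}
By the proof of Theorem~\ref{thm:main}, each set in question is an algebraic
totally geodesic submanifold $M$ of dimension at least two, or a real form of
one. By Wright's theorem~\cite{Wri}, there are finitely many such $M$ up to
$\Mod$. Fix one of them.

By Proposition~\ref{prop:aut}, there is a subgroup $\Gamma'\subset\Gamma$ that
is normal and of finite index in $\Aut^\pm(M)$. It acts freely, and
$M/\Gamma'$ is quasi-projective, so its mod $2$ homology is
finite-dimensional. Each antiholomorphic involution of $M$ descends to one of
finitely many involutions $\bar\sigma$ of $M/\Gamma'$. By Smith's
inequality~\cite[Chapter III]{Bre}, the total mod $2$ Betti number of the
fixed locus of $\bar\sigma$ is at most that of $M/\Gamma'$. So this locus has
finitely many components.

Its preimage in $M$ is the union of the fixed loci of the lifts of
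$\bar\sigma$. These loci are disjoint, because $\Gamma'$ acts freely, and the
nonempty ones are connected, because they are totally geodesic. They form a
locally finite family, by proper discontinuity. They are therefore the
components of the preimage, and they fall into finitely many $\Gamma'$-orbits.
This proves finiteness. Local finiteness follows from that of the translates
of $M$ in $\T$ and that of the real forms in $M$.\qed

\begin{thebibliography}{EMMW}

\bibitem[An1]{Ant1} S.~M. Antonakoudis, \emph{Teichm\"uller spaces and bounded
symmetric domains do not mix isometrically}, Geom. Funct. Anal. 27 (2017);
arXiv:1510.07326.

\bibitem[An2]{Ant2} S.~M. Antonakoudis, \emph{Isometric disks are
holomorphic}, Invent. Math. 207 (2017).

\bibitem[AW]{AW} F.~Arana-Herrera and A.~Wright, \emph{The geometry of totally
geodesic subvarieties of moduli spaces of Riemann surfaces}, preprint, 2024.

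\bibitem[AEM]{AEM} A.~Avila, A.~Eskin and M.~M\"oller, \emph{Symplectic and
isometric $\mathrm{SL}(2,\R)$-invariant subbundles of the Hodge bundle},
J. Reine Angew. Math. 732 (2017).

\bibitem[BS]{BS} F.~Benirschke and C.~Serv\'an, \emph{Isometric embeddings of
Teichm\"uller spaces are covering constructions}, Adv. Math. (2024).

\bibitem[Br]{Bre} G.~Bredon, \emph{Introduction to compact transformation
groups}, Academic Press, 1972.

\bibitem[CG]{CG} J.~Cheeger and D.~Gromoll, \emph{On the structure of complete
manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).

\bibitem[C+]{Toy} Y.~Chen, R.~Chernov, M.~Flores, M.~Fortier Bourque, S.~Lee
and B.~Yang, \emph{Toy Teichm\"uller spaces of real dimension 2: the pentagon
and the punctured triangle}, Geom. Dedicata 197 (2018).

\bibitem[Du]{Dum} D.~Dumas, \emph{Skinning maps are finite-to-one}, Acta Math.
215 (2015).

\bibitem[EFW]{EFW} A.~Eskin, S.~Filip and A.~Wright, \emph{The algebraic hull
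of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).

\bibitem[EMMW]{EMMW} A.~Eskin, C.~McMullen, R.~Mukamel and A.~Wright,
\emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. 33
(2020).

\bibitem[EM]{EM} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary
measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math.
IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation,
equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on
moduli space}, Ann. of Math. 182 (2015).

\bibitem[Fi1]{Fil} S.~Filip, \emph{Splitting mixed Hodge structures over
affine invariant manifolds}, Ann. of Math. 183 (2016).

\bibitem[Fi2]{Fil2} S.~Filip, \emph{Zero Lyapunov exponents and monodromy of
the Kontsevich--Zorich cocycle}, Duke Math. J. 166 (2017).

\bibitem[Fo]{For} G.~Forni, \emph{Deviation of ergodic averages for
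area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem[FR]{FR} M.~Fortier Bourque and K.~Rafi, \emph{Non-convex balls in the
Teichm\"uller metric}, J. Differential Geom. 110 (2018).

\bibitem[GL]{GL} F.~Gardiner and N.~Lakic, \emph{Quasiconformal Teichm\"uller
theory}, Amer. Math. Soc., 2000.

\bibitem[Hu]{Hub} J.~H. Hubbard, \emph{Teichm\"uller theory and applications
to geometry, topology, and dynamics}, Vol.~1, Matrix Editions, 2006.

\bibitem[Ji]{Jia} L.~Jia, \emph{Totally geodesic submanifolds of Teichm\"uller
space in complex dimension at least three}, arXiv:2609.15602.

\bibitem[Ko]{Kob} S.~Kobayashi, \emph{Hyperbolic complex spaces}, Springer,
1998.

\bibitem[MMW]{MMW} C.~McMullen, R.~Mukamel and A.~Wright, \emph{Cubic curves
and totally geodesic subvarieties of moduli space}, Ann. of Math. 185 (2017).

\bibitem[Re]{Rees} M.~Rees, \emph{Teichm\"uller distance is not
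$C^{2+\epsilon}$}, Proc. London Math. Soc. 88 (2004).

\bibitem[Ro]{Roy} H.~L. Royden, \emph{Automorphisms and isometries of
Teichm\"uller space}, Ann. of Math. Studies 66 (1971), 369--384.

\bibitem[Sc]{Sch} W.~Schmid, \emph{Variation of Hodge structure: the
singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Sh]{Shi} B.~Shiffman, \emph{On the removal of singularities of
analytic sets}, Michigan Math. J. 15 (1968).

\bibitem[Vee]{Vee} W.~Veech, \emph{Moduli spaces of quadratic differentials},
J. Analyse Math. 55 (1990).

\bibitem[Ver]{Ver} J.-L. Verdier, \emph{Stratifications de Whitney et
th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem[Wr]{Wri} A.~Wright, \emph{Totally geodesic submanifolds of
Teichm\"uller space}, J. Differential Geom. 115 (2020).

\end{thebibliography}

\end{document}
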